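\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\title{Pair Correlation of Fractional Powers Modulo One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the sequence $\alpha n^\theta$ has Poissonian pair correlation modulo one for every $\alpha \neq 0$ and every $0 < \theta < 4/9$. This was known for $\theta < 77/208$. The same argument gives the expected average of the number of representations as a sum of two squares over every interval $(x, x + x^{3/10 + \epsilon}]$.
\end{abstract}

\section{Introduction and Main Results}

A real sequence $(x_n)$ has {\it Poissonian pair correlation} if, for every $s > 0$,
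\begin{equation} \label{ppc}
\lim_{N \to \infty} \frac{1}{N} \# \Bigl\{ 1 \le m \neq n \le N : \| x_m - x_n \| \le \frac{s}{N} \Bigr\} = 2s.
\end{equation}
Independent uniform random points have this property almost surely. So does $\alpha n^\theta$ for almost all $\alpha$, as shown by Rudnick and Sarnak \cite{RuS} for integers $\theta \ge 2$ and by Rudnick and Technau \cite{RT} for $0 < \theta < 1$. Much less is known about individual sequences. The following is Conjecture 2 in \cite{RS}.
\begin{conj} \label{conj1}
Let $\alpha \neq 0$ and $\theta > 0$, with $\theta \notin \Z$ and $\theta \neq 1/2$. Then $x_n = \alpha n^\theta$ satisfies \eqref{ppc}.
\end{conj}
The exponent $1/2$ is a real exception. Elkies and McMullen \cite{EM} found that the gaps of $\sqrt{n}$ modulo one are not Poissonian, and \eqref{ppc} holds for $\sqrt{n}$ only after the squares are removed \cite{EMV}.

Lutsko, Sourmelidis and Technau \cite{LST} proved Conjecture \ref{conj1} for $\theta < 14/41 = 0.3414\ldots$. Radziwi\l{}\l{} and Shubin \cite{RS} reached $\theta < 43/117 = 0.3675\ldots$ and showed that their approach stops at $2/5$ even with optimal counting estimates. The widest range so far is $\theta < 77/208 = 0.3701\ldots$, which Wang \cite{W} deduced from Huxley's lattice point estimate \cite{H}. Wang also announces further joint work with Shubin, without stating a range. We prove the conjecture in a range that goes past $2/5$.
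\begin{thm} \label{thm1}
Let $\alpha \neq 0$ and $0 < \theta < 4/9 = 0.4444\ldots$. Then $x_n = \alpha n^\theta$ satisfies \eqref{ppc} for every $s > 0$.
\end{thm}
We do not obtain the whole interval $0 < \theta < 1/2$, and Conjecture \ref{conj1} remains open for $\theta \ge 4/9$.

\bigskip

The method also applies to $r(n)$, the number of representations of $n$ as a sum of two squares.
\begin{thm} \label{thm2}
Let $\epsilon > 0$. As $x \to \infty$, uniformly for $x^{3/10 + \epsilon} \le H \le x$,
\[
\sum_{x < n \le x + H} r(n) \sim \pi H.
\]
\end{thm}
The recent bound of Cen, Gao, Zhang and Zhang \cite{CGZZ} in the circle problem gives this with $209/670 = 0.3119\ldots$ in place of $3/10$.

\bigskip

Both theorems come from a count of lattice points near the dilates of a curve. Fix $C_0 \ge 2$. Let $F$ be a real $C^3$ function on an interval $\mathcal{I} \subset [-C_0, C_0]$ with
\begin{equation} \label{F}
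C_0^{-1} \le |F''| \le C_0 \; \; \text{ and } \; \; |F'''| \le C_0.
\end{equation}
Let $K, X, Y \ge 1$, and let $\mathcal{T} \subset [C_0^{-1}, C_0]$ be a set whose elements are at least $1/K$ apart. For $t \in \mathcal{T}$, let $J_t \subset t X \mathcal{I}$ be an interval. Put
\[
f_t(x) := t Y F \Bigl( \frac{x}{tX} \Bigr) \; \; \text{ and } \; \; \delta_0 := \frac{Y^{2/5}}{K^{1/10} X^{4/5}} + \frac{Y^{11/29}}{X^{24/29}}.
\]
\begin{prop} \label{prop1}
Let $0 < \epsilon \le 0.1$, $X \le Y \le X^{3/2}$ and $X^\epsilon \delta_0 \le \Delta \le 1$. For any intervals $U_t \subset \R / \Z$ of length at most $\Delta$,
\[
\sum_{t \in \mathcal{T}} \Big| \# \{ x \in J_t \cap \Z : f_t(x) \in U_t \bmod 1 \} - |U_t| |J_t| \Big| \ll_{\epsilon, C_0} K \Delta X^{1 - \epsilon/30}.
\]
\end{prop}
For one curve with $Y = X$, this counts the points in a strip of area $X^{3/5 + \epsilon}$. The exponent $3/5$ is that of Swinnerton-Dyer \cite{SD} for points lying exactly on the curve. Applied to one curve at a time, Proposition \ref{prop1} would give $\theta < 2/5$. The factor $K^{-1/10}$ takes us to $4/9$.

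Proposition \ref{prop1} rests on a twelfth moment estimate. An {\it affine lattice of density $d$} is a translate of a lattice in $\R^2$ of covolume $1/d$. The group $\mathrm{ASL}_2(\R)$ of affine maps of determinant one acts transitively on these, and $\E$ denotes the mean for the invariant probability measure. For $z = (x,y)$ and $\tau \in \R$, define
\[
q(z) := y - x^2, \qquad u_\tau z := (x - \tau, \, y - 2 \tau x + \tau^2).
\]
The maps $u_\tau$ form a one-parameter subgroup of $\mathrm{ASL}_2(\R)$ which preserves $q$. Given $A \ge 3$, an affine lattice $\Lambda$ and a finite set $I \subset \Z$, put
\begin{equation} \label{weights}
r_\tau(\Lambda) := \sum_{z \in \Lambda} (1 + |u_\tau z|)^{-A} \; \; \text{ and } \; \; w_I(\Lambda) := \sum_{j \in I} r_j(\Lambda)^2.
\end{equation}
\begin{prop} \label{prop2}
Let $\psi$ be a Schwartz function with $\hat{\psi}$ supported in $1/2 \le |\xi| \le 2$. Let $I$ be a set of $L$ consecutive integers. For $j \in I$, let $a_j$ be a function supported in $[j-1, j+1]$, with $|a_j| \le 1$ and Lipschitz constant at most $2$. Put
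\[
S_I(\Lambda) := \sum_{z = (x,y) \in \Lambda} \; \sum_{j \in I} a_j(x) \psi(q(z)).
\]
Then, for every density $d > 0$ and every $\epsilon > 0$,
\[
\E \, \frac{|S_I|^{12}}{w_I^5} \ll_{\epsilon, A, \psi} L^{1 + \epsilon} (d + d^2).
\]
\end{prop}

Several ingredients come from earlier work. The reduction of \eqref{ppc} to lattice points near level curves, with an inversion for the small levels, appears in \cite{W}. Cutting a curve into arcs and comparing them through integer matrices is the method of Bombieri and Iwaniec \cite{BI} and Iwaniec and Mozzochi \cite{IM}. Our arcs are so long that only triangular matrices occur, and the second spacing problem of that method becomes elementary. The flow $u_\tau$ on affine lattices was used in \cite{EM}. Proposition \ref{prop2} is an analogue of the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{GIOW}; see \cite{CIW, CLPY} for weighted Euclidean versions. Its proof by repeated linearization follows the scheme of \cite{PS, BHS}. A related use of harmonic analysis for unipotent flows goes through restricted projection theorems \cite{GGW, LMW}.

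Section 2 collects some lemmas. In Sections 3 to 6, we deduce Proposition \ref{prop1} from Proposition \ref{prop2}. The latter is proved, independently of those sections, in Section 7. The two theorems follow in Sections 8 and 9.

\bigskip

{\bf Notation.} We write $\| x \|$ for the distance from $x$ to $\Z$, $e(x) = e^{2 \pi i x}$ and $\hat{\psi}(\xi) = \int \psi(v) e(-v \xi) dv$. The length of an interval $J$ is $|J|$ and the Euclidean norm of $z$ is $|z|$. Both $f \ll g$ and $f = O(g)$ mean $|f| \le C g$ for a constant $C$, and $f \asymp g$ means $f \ll g \ll f$. Subscripts show what $C$ may depend on. In Sections 3 to 6, it may depend on $\epsilon$ and $C_0$, and $X$ is large in terms of these.

\section{Properties of the weights and some lemmas}

If $|x - \tau| \le 2$, then $1 + |u_\tau z| \asymp 1 + |q(z)|$. Also, $1 + |u_v z| \asymp 1 + |z|$ for $|v| \le 1$. Hence,
\begin{equation} \label{basic}
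\mathop{\sum_{z \in \Lambda}}_{|x - \tau| \le 1} (1 + |q(z)|)^{-A} \ll_A r_\tau(\Lambda), \; \; \text{ and } \; \; r_\tau \asymp_A r_{\tau'} \text{ when } |\tau - \tau'| \le 1.
\end{equation}
The first lemma describes linear maps which change the weights very little.

\begin{lem} \label{distort}
Let $L \ge 1$ and $|\tau| \ll L$. Suppose that the real matrix $h$ satisfies
\[
h = \begin{pmatrix} 1 + O(\rho L^{-2}) & O(\rho L^{-3}) \\ O(\rho L^{-1}) & 1 + O(\rho L^{-2}) \end{pmatrix}.
\]
Then $|u_\tau h z - u_\tau z| \ll \rho (1 + |u_\tau z| / L)$ for all $z \in \R^2$.
\end{lem}

Proof: Let $\zeta = |u_\tau z|$. Then $x \ll L + \zeta$ and $y \ll L(L + \zeta)$. So the two coordinates of $hz - z$ are $O(\rho (L + \zeta) / L^2)$ and $O(\rho (L + \zeta) / L)$. The linear part of $u_\tau$ subtracts $2 \tau$ times the first from the second, and the lemma follows.

\begin{lem} \label{second}
On affine lattices of density $d$, we have $\E \, r_\tau^2 \ll d + d^2$.
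\end{lem}

Proof: By invariance, we may take $\tau = 0$. Let $\rho(z) = (1 + |z|)^{-A}$. The mean of $r_0^2$ over the translates of a lattice $\Lambda_0$ is $d \sum_{v \in \Lambda_0} (\rho * \rho)(v)$. The term $v = 0$ is $O(d)$. By Siegel's mean value theorem \cite{S}, the mean of $\sum_{v \neq 0} (\rho * \rho)(v)$ over lattices $\Lambda_0$ of covolume $1/d$ is $d \int \rho * \rho \ll d$. This gives the lemma.

\bigskip

We quote three known results. Let $\Gamma(v) := (v, v^2, v^3)$.

\begin{lem}[Bourgain-Demeter-Guth] \label{bdg}
Let $B$ be a power of $2$. For $0 \le i < B$, let $G_i \in L^{12}(\R^3)$ have Fourier support within distance $C B^{-3}$ of $\Gamma([i/B, (i+1)/B])$. Then
\[
\int_{\R^3} \Big| \sum_i G_i \Big|^{12} \ll_{\epsilon, C} B^\epsilon \biggl( \sum_i \Bigl( \int_{\R^3} |G_i|^{12} \Bigr)^{1/6} \biggr)^6.
\]
\end{lem}

Proof: This is from \cite{BDG}. For the present form, see Theorem 1.2 and Lemma 3.6 in \cite{GLYZ}.

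\begin{lem}[Selberg] \label{selberg}
For any interval $U \subset \R / \Z$ and any integer $H \ge 1$, there are trigonometric polynomials $Q^- \le 1_U \le Q^+$ of degree at most $H$ with $\int_0^1 Q^{\pm} = |U| \pm 1/(H+1)$.
\end{lem}

Proof: See Chapter 1 of \cite{M}.

\begin{lem}[van der Corput] \label{vdc}
If $f$ is real and $|f''| \asymp \lambda$ on an interval $J$ of length $O(X)$, where $X \ge 1$, then $\sum_{x \in J \cap \Z} e(f(x)) \ll X \lambda^{1/2} + \lambda^{-1/2}$.
\end{lem}

Proof: This is Theorem 2.2 of \cite{GK}.

\section{Proof of Proposition \ref{prop1}: Reduction to Short Arcs}

Changing signs if necessary, we assume $F'' > 0$. We extend $F$ to $\R$ by making $F''$ constant on each side of $\mathcal{I}$. Then $F'' \asymp 1$ and $F''$ is Lipschitz, which is all that we use. Put
\[
\eta := \epsilon / 10, \qquad \sigma := X^{-\eta}, \qquad Z := X^{\eta / 10}.
\]
Fix an even Schwartz function $\phi$ such that $\hat{\phi} = 1$ on $[-1,1]$ and $\hat{\phi} = 0$ outside $[-2,2]$. Then $\psi(v) := \phi(v) - \frac{1}{2} \phi(v/2)$ is as in Proposition \ref{prop2}. For $\delta \in \{1, 1/2, 1/4, \ldots\}$, define
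\[
E(\delta) := \sum_{t \in \mathcal{T}} \max_{c \in \R} \bigg| \sum_{x \in J_t \cap \Z} \; \sum_{y \in \Z} \psi \Bigl( \frac{y - f_t(x) - c}{\delta} \Bigr) \bigg|.
\]
These sums control the counting function. Indeed, let
\[
\phi_\delta(v) := \frac{1}{\delta} \sum_{y \in \Z} \phi \Bigl( \frac{y - v}{\delta} \Bigr) = \sum_{h \in \Z} \hat{\phi}(h \delta) e(hv).
\]
We have $\phi_2 = 1$ and $\phi_\delta(v) - \phi_{2\delta}(v) = \delta^{-1} \sum_y \psi((y-v)/\delta)$. The polynomials of Lemma \ref{selberg} with $H = 1/\delta$ satisfy $Q^\pm = Q^\pm * \phi_\delta$ on $\R/\Z$ and $\int_0^1 |Q^\pm| \le |U| + \delta$. Writing $\phi_\delta - 1$ as a telescoping sum, we obtain
\begin{align} \label{count}
\sum_{t \in \mathcal{T}} \Big| \# \{ x \in J_t \cap \Z &: f_t(x) \in U_t \bmod 1 \} - |U_t| \, \#(J_t \cap \Z) \Big| \nonumber \\
&\ll K X \delta + (\Delta + \delta) \sum_{\delta \le \delta' \le 1} \frac{E(\delta')}{\delta'}
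\end{align}
for any $0 < \Delta \le 1$ and any intervals with $|U_t| \le \Delta$. Here $\delta'$ runs over powers of $2$.

We claim that
\begin{equation} \label{claim}
E(\delta) \le K X^{1 - \eta/2} \delta \; \; \text{ whenever } \; \; X^{\epsilon/2} \delta_0 \le \delta \le 1.
\end{equation}
Proposition \ref{prop1} follows from \eqref{claim} on taking $X^{-\epsilon/2} \Delta \le \delta < 2 X^{-\epsilon/2} \Delta$ in \eqref{count}.

We prove \eqref{claim} by downward induction on $\delta$. So fix $\delta$ in this range, and suppose that \eqref{claim} holds for all larger values. Put
\[
P := \Bigl( \frac{Y}{\delta} \Bigr)^{1/2}, \qquad \ell := \frac{X}{P}, \qquad d := \ell \delta, \qquad M := K X \delta = K P d.
\]
Then $f_t'' \asymp Y / X^2 = \delta / \ell^2$. Thus a strip of width $\delta$ around each curve consists of $O(P)$ nearly straight pieces of length $\ell$ and area $d$. We have $P d^7 = \delta^{10} X^7 Y^{-3}$ and $P^{5/3} d^7 = \delta^{29/3} X^7 Y^{-8/3}$. So the hypothesis $\delta \ge X^{\epsilon/2} \delta_0$ gives
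\begin{equation} \label{room}
\frac{Y}{X} \Bigl( 1 + \frac{K}{P^{2/3}} \Bigr) \ll X^{-4 \epsilon} K P d^7.
\end{equation}
It also gives $\delta \ge X^{-13/29}$. Hence $\ell \ge 1$ and $X^{1/2} \le P \le X$.

By Poisson summation in $y$ and Lemma \ref{vdc} with $\lambda = \ell^{-2}$,
\[
E(\delta) \ll \sum_t \delta \sum_{1/2 \le |h| \delta \le 2} \Big| \sum_{x \in J_t \cap \Z} e(h f_t(x)) \Big| \ll K (P + \ell) \ll \frac{M}{d}.
\]
This proves \eqref{claim} if $d \ge 1/\sigma$. From now on, we assume $d < 1/\sigma$. Since $\delta^{3/2} = d Y^{1/2} / X$, this implies $\delta \le X^{-1/7}$.

Add to each $f_t$ the constant $c$ at which the maximum in $E(\delta)$ is attained, and keep the name $f_t$. By the induction hypothesis and \eqref{count} with $2 \delta$ in place of $\delta$,
\begin{equation} \label{upper}
\sum_t \# \{ (x,y) \in \Z^2 : x \in J_t, \, |y - f_t(x)| \le \Delta' \} \ll K X \Delta' \qquad (\delta \le \Delta' \le 1/4).
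\end{equation}
The implied constant is the same at every step of the induction.

Now let
\[
L := (\sigma P)^{1/3} \ge X^{1/7} \; \; \text{ and } \; \; b(v) := \max(0, 1 - |v|).
\]
An {\it arc} is a pair $a = (t, \xi)$ with $t \in \mathcal{T}$, $\xi \in L \ell \, \Z$ and $[\xi - C_1 L \ell, \xi + C_1 L \ell] \subset J_t$, where $C_1$ is a large constant depending on $C_0$. There are $O(KP/L)$ arcs. Put
\[
S_a := \sum_{(x,y) \in \Z^2} b \Bigl( \frac{x - \xi}{L \ell} \Bigr) \psi \Bigl( \frac{y - f_t(x)}{\delta} \Bigr).
\]
For each $t$, the sum of the weights $b((x - \xi)/L\ell)$ equals $1_{J_t}(x)$ for all but $O(L \ell)$ integers $x$, and each of these contributes $O(1)$. As $L \ell \le X \delta (\delta^2 Y)^{-1/3} \le X^{1 - 1/29} \delta$, we get
\begin{equation} \label{arcs}
E(\delta) \le \sum_a |S_a| + O(\sigma M).
\end{equation}

Next, we attach an affine lattice to each arc. Let $\kappa_a := X^2 f_t''(\xi) / 2Y \asymp 1$. Divide the arcs into $O(1/\sigma)$ {\it classes}, in each of which $\kappa_a = \kappa + O(\sigma)$ for a single number $\kappa \asymp 1$. For an arc in the class of $\kappa$, put
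\[
\ell_a := \ell \kappa^{-1/6} \kappa_a^{-1/3}, \qquad \delta_a := \delta \kappa^{-1/3} \kappa_a^{1/3}, \qquad L_\kappa := L \kappa^{1/2},
\]
and
\[
T_a(x,y) := \Bigl( \frac{x - \xi}{\ell_a}, \, \frac{y - f_t(\xi) - f_t'(\xi)(x - \xi)}{\delta_a} \Bigr), \qquad \Lambda_a := T_a \Z^2.
\]
All the $\Lambda_a$ in one class have exactly the same density $d \kappa^{-1/2}$. Moreover, $\delta_a = (1 + O(\sigma)) \delta$ and $f_t''(\xi) \ell_a^2 / 2 = \delta_a$. Let $\tilde{z} = (\tilde{x}, \tilde{y}) = T_a(x,y)$ with $\tilde{x} \ll L$. Taylor's formula gives
\begin{equation} \label{taylor}
\frac{y - f_t(x)}{\delta_a} = q(\tilde{z}) + O \Bigl( \frac{|\tilde{x}|^3}{P} \Bigr) = q(\tilde{z}) + O(\sigma), \qquad \frac{x - \xi}{L \ell} = \frac{\tilde{x}}{L_\kappa} + O(\sigma).
\end{equation}
Take $A = 200 / \eta$ in \eqref{weights}, and define
\[
S(\Lambda) := \sum_{z \in \Lambda} b \Bigl( \frac{x}{L_\kappa} \Bigr) \psi(q(z)), \qquad R_a := \sum_{|j| \le 3 L_\kappa} r_j(\Lambda_a), \qquad W_a := \sum_{|j| \le 3 L_\kappa} r_j(\Lambda_a)^2.
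\]
By \eqref{taylor}, \eqref{basic} and the rapid decay of $\psi$ and $\psi'$,
\begin{equation} \label{model}
S_a = S(\Lambda_a) + O(\sigma R_a) \; \; \text{ and } \; \; S_a \ll R_a.
\end{equation}
The function $S$ is the sum $S_I$ of Proposition \ref{prop2}, with $I = \{ j : |j| \le 2 L_\kappa \}$ and $a_j(x) = b(x / L_\kappa) b(x - j)$.

\section{Proof of Proposition \ref{prop1}: Estimation of $R_a$ and $W_a$}

In this section, we show that
\begin{equation} \label{RW}
\sum_a R_a \ll Z^3 M \; \; \text{ and } \; \; \sum_a W_a \ll \sigma^{-2} M.
\end{equation}
For $|j| \le 3 L_\kappa$, let $N_{a,j}$ be the number of $z \in \Z^2$ in the ellipse $|u_j T_a z| \le Z$. For any $\rho \ge 1$, the number of $z \in \Z^2$ with $|u_j T_a z| \le \rho$ is $\ll (1 + \rho \ell)(1 + \rho \delta) \ll \rho^2 X$. By the choice of $A$,
\[
r_j(\Lambda_a) \le N_{a,j} + O(X^{-10}).
\]
There are $O(KP)$ pairs $(a,j)$, so the last term is negligible.

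Put $x_{a,j} := \xi + j \ell_a$. For fixed $t$, any interval of length $\ell$ contains $x_{a,j}$ for $O(1)$ pairs $(a,j)$. By \eqref{taylor}, a point counted by $N_{a,j}$ satisfies
\begin{equation} \label{near}
x - x_{a,j} \ll Z \ell \; \; \text{ and } \; \; y - f_t(x) \ll Z^2 \delta.
\end{equation}
It also has $x \in J_t$, because $Z \le L$ and $C_1$ is large. For fixed $t$, each point is counted $O(Z)$ times. So \eqref{upper} gives $\sum_{a,j} N_{a,j} \ll Z^3 M$, which is the first bound in \eqref{RW}.

If the points counted by $N_{a,j}$ are not collinear, Pick's theorem for their convex hull gives $N_{a,j} \ll 1 + Z^2 d \ll Z^2 / \sigma$. These pairs $(a,j)$, and those with $N_{a,j} \le 1$, contribute $O(Z^5 M / \sigma)$ to $\sum N_{a,j}^2$.

Otherwise, the points form an arithmetic progression with some difference $(v_1, v_2) \neq (0,0)$, where $v_1 \ge 0$. Suppose $\nu \le N_{a,j} < 2 \nu$ with $\nu \ge 2$ a power of $2$. Applying \eqref{near} and Taylor's formula to the first and last points, we have
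\[
\nu v_1 \ll Z \ell \; \; \text{ and } \; \; \nu |v_2 - f_t'(x_{a,j}) v_1| \ll Z^2 \delta.
\]
As $Z^2 \delta = o(1)$, we must have $v_1 \ge 1$. Given $t$ and $v_1$, there are $O(v_1 Y / X)$ possible $v_2$. Given also $v_2$ and $\nu$, the point $x_{a,j}$ lies in an interval of length $O(Z^2 \ell^2 / \nu v_1)$. This leaves $O(1 + Z^2 \ell / \nu v_1) = O(Z^2 \ell / \nu v_1)$ pairs $(a,j)$. Hence, the contribution to $\sum N_{a,j}^2$ is
\[
\ll K \sum_{v_1 \ll Z \ell} \frac{v_1 Y}{X} \sum_{\nu \ll Z \ell / v_1} \nu^2 \cdot \frac{Z^2 \ell}{\nu v_1} \ll Z^3 K \frac{Y \ell^2}{X} \log X = Z^3 M \log X.
\]
This proves \eqref{RW}.

\bigskip

Call an arc {\it major} if there is a non-zero $(v_1, v_2) \in \Z^2$ with
\begin{equation} \label{majordef}
|v_1| \le \ell / L \; \; \text{ and } \; \; |v_2 - f_t'(\xi) v_1| \le \delta,
\end{equation}
and {\it minor} otherwise. Again we may take $v_1 \ge 1$. Each triple $(t, v_1, v_2)$ accounts for $O(\ell / L v_1)$ arcs. So the number of major arcs is $\ll K (Y/X) (\ell / L)^2 = M / L^2$. By \eqref{model}, \eqref{RW} and the Cauchy-Schwarz inequality,
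\begin{equation} \label{major}
\sum_{a \text{ major}} |S_a| \ll \Bigl( \frac{M}{L^2} \cdot L \Bigr)^{1/2} \Bigl( \sum_a W_a \Bigr)^{1/2} \ll \frac{M}{\sigma L^{1/2}} \ll \sigma M.
\end{equation}

\section{Proof of Proposition \ref{prop1}: Spacing of the Minor Arcs}

Fix one class. Let $\mathcal{C} \subset \mathrm{ASL}_2(\R)$ be the set of maps $g z = u_\tau (h z + (0,c))$ with $h = (h_{ij}) \in \mathrm{SL}_2(\R)$ and
\[
|\tau| \le \sigma L, \quad |c| \le \sigma^2, \quad |h_{21}| \le \frac{\sigma^2}{L}, \quad |h_{11} - 1| \le \frac{\sigma^2}{L^2}, \quad |h_{12}| \le \frac{\sigma^2}{L^3}.
\]
Then $h_{22} = 1 + O(\sigma^2 / L^2)$. As Haar measure, we take Lebesgue measure on the translation part times the measure $dh_{11} dh_{12} dh_{21} / |h_{11}|$ on the linear part. The translation part of $g$ is $(-\tau, c + \tau^2)$. Once this is fixed, the linear part runs over a left translate of the set of $h$. Hence,
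\begin{equation} \label{vol}
\mathrm{vol}(\mathcal{C}) \asymp \sigma^9 L^{-5}.
\end{equation}

We first check that, for $g \in \mathcal{C}$,
\begin{equation} \label{stable}
S(g \Lambda_a) = S(\Lambda_a) + O(\sigma R_a) \; \; \text{ and } \; \; w_I(g \Lambda_a) \ll W_a.
\end{equation}
By Lemma \ref{distort}, replacing $z$ by $hz + (0,c)$ moves $u_j z$ by $O(\sigma^2 (1 + |u_j z|))$ when $|j| \le 3 L_\kappa$. So it changes $r_j$ by a bounded factor. As a function of $u_j z$, the term $a_j(x) \psi(q(z))$ has local Lipschitz constant $O((1 + |u_j z|)^{-A-1})$. So $S$ changes by $O(\sigma^2 R_a)$. After this, the map $u_\tau$ preserves $q$, changes $b(x / L_\kappa)$ by $O(\sigma)$ and only for $|x| \le 2 L_\kappa$, and replaces $r_j$ by $r_{j + \tau}$. Now \eqref{stable} follows from \eqref{basic}.

Next, we claim that the sets $\mathcal{C} \Lambda_a$ have little overlap. Namely, for every affine lattice $\Lambda$,
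\begin{equation} \label{overlap}
\# \{ (a,g) : a \text{ minor and in the class}, \, g \in \mathcal{C}, \, g \Lambda_a = \Lambda \} \ll \mu := \frac{Y}{X} \Bigl( 1 + \frac{K}{P^{2/3}} \Bigr).
\end{equation}

Proof of claim: Fix one such pair $(a,g)$, and let $(a', g')$ be another, with $a' = (t', \xi')$. The map $T_{a'}^{-1} g'^{-1} g T_a$ preserves $\Z^2$ and has determinant one. So its linear part is some $\gamma = (\gamma_{ij}) \in \mathrm{SL}_2(\Z)$. The linear part of $g'^{-1} g$ is
\begin{equation} \label{matrix}
h'^{-1} \begin{pmatrix} 1 & 0 \\ 2 (\tau' - \tau) & 1 \end{pmatrix} h = \begin{pmatrix} 1 + O(\sigma^2 L^{-2}) & O(\sigma^2 L^{-3}) \\ O(L) & 1 + O(\sigma^2 L^{-2}) \end{pmatrix}.
\end{equation}
It is also equal to
\[
\begin{pmatrix} 1 / \ell_{a'} & 0 \\ - f_{t'}'(\xi') / \delta_{a'} & 1 / \delta_{a'} \end{pmatrix} \gamma \begin{pmatrix} \ell_a & 0 \\ f_t'(\xi) \ell_a & \delta_a \end{pmatrix}.
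\]
The upper right entry here is $\gamma_{12} \delta_a / \ell_{a'}$. Since $\ell / \delta = P X / Y$ and $L^3 = \sigma P$, we get
\[
\gamma_{12} \ll \frac{\sigma^2 \ell}{\delta L^3} = \frac{\sigma X}{Y} \le \sigma.
\]
Thus $\gamma_{12} = 0$. The upper left entry is then $\gamma_{11} \ell_a / \ell_{a'}$, so $\gamma_{11} = \gamma_{22} = 1$. The first column of \eqref{matrix} now gives
\begin{equation} \label{coincide}
\kappa_{a'} - \kappa_a \ll \frac{\sigma^2}{L^2} \le P^{-2/3} \; \; \text{ and } \; \; f_{t'}'(\xi') - f_t'(\xi) - \gamma_{21} \ll \frac{L \delta}{\ell} = \frac{L}{P} \cdot \frac{Y}{X}.
\end{equation}
Write $v' = \xi' / t' X$. Then $f_{t'}'(\xi') = (Y/X) F'(v')$ and $\kappa_{a'} = F''(v') / 2t'$. By the second part of \eqref{coincide}, there are $O(Y/X)$ choices of $\gamma_{21}$, and each determines $v'$ up to $O(L/P)$. As $L / P \le P^{-2/3}$, the first part then determines $t'$ up to $O(P^{-2/3})$. This leaves $O(1 + K P^{-2/3})$ choices of $t'$. For each of them, $\xi' = t' X v'$ is known up to $O(L \ell)$, which leaves $O(1)$ choices. So there are $O(\mu)$ possible pairs $(\gamma, a')$.

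Each pair $(\gamma, a')$ determines the linear part of $g'$. It remains to show that it determines $g'$. Suppose $g', g'' \in \mathcal{C}$ have the same linear part and $g' \Lambda_{a'} = g'' \Lambda_{a'}$. Then $2(\tau'' - \tau')$ is the lower left entry of $h'' h'^{-1}$, so $\tau' - \tau'' \ll \sigma^2 / L$. The map $g''^{-1} g'$ preserves $\Lambda_{a'}$ and is the translation by
\[
h''^{-1} \bigl( \tau'' - \tau', \, c' - c'' + (\tau' - \tau'')^2 \bigr) = \bigl( O(\sigma^2 / L), \, O(\sigma^2) \bigr).
\]
Under the linear part of $T_{a'}^{-1}$, this becomes an integer vector which satisfies \eqref{majordef} for the arc $a'$. As $a'$ is minor, the vector is zero and $g' = g''$. This proves \eqref{overlap}.

\section{Completing the proof of Proposition \ref{prop1}}

Let $S_a^* := \inf_{g \in \mathcal{C}} |S(g \Lambda_a)|$. The space of affine lattices of density $d \kappa^{-1/2}$ has total Haar volume $\asymp 1/d$. So, by \eqref{vol}, \eqref{stable}, \eqref{overlap} and Proposition \ref{prop2}, the minor arcs of one class satisfy
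\begin{align*}
\sum_a \frac{(S_a^*)^{12}}{W_a^5} &\ll \frac{L^5}{\sigma^9} \sum_a \int_{\mathcal{C}} \frac{|S(g \Lambda_a)|^{12}}{w_I(g \Lambda_a)^5} dg \ll \frac{L^5}{\sigma^9} \cdot \frac{\mu}{d} \, \E \, \frac{|S|^{12}}{w_I^5} \\
&\ll \sigma^{-9} \mu L^{6 + \eta} (1 + d) \ll \sigma^{-11} \mu L^6.
\end{align*}
We sum over the $O(1/\sigma)$ classes and apply H\"{o}lder's inequality. By \eqref{RW} and \eqref{room},
\begin{align*}
\Bigl( \sum_{a \text{ minor}} S_a^* \Bigr)^{12} &\le \Bigl( \sum_{a \text{ minor}} \frac{(S_a^*)^{12}}{W_a^5} \Bigr) \Bigl( \sum_a W_a \Bigr)^5 \Bigl( \sum_a 1 \Bigr)^6 \\
&\ll \sigma^{-22} \mu M^5 (KP)^6 = \sigma^{-22} \frac{\mu}{K P d^7} M^{12} \ll (\sigma M)^{12}.
\end{align*}
By \eqref{model} and \eqref{stable}, $|S_a| \le S_a^* + O(\sigma R_a)$. Together with \eqref{arcs}, \eqref{RW} and \eqref{major}, this yields
\[
E(\delta) \ll \sigma Z^3 M = K X^{1 - 7 \eta / 10} \delta.
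\]
For large $X$, we obtain \eqref{claim}. This closes the induction and proves Proposition \ref{prop1}.

\section{Proof of Proposition \ref{prop2}}

Let $B$ be a large power of $2$, to be chosen in terms of $\epsilon$ and $A$ only, and put $R := B^3$. In this section, $C$ denotes constants which depend only on $\epsilon$ and $A$. Implied constants may also depend on $B$ and $\psi$.

We make two reductions. Firstly, we replace $1 + |u_\tau z|$ by $1 + |u_\tau z| / R$ in \eqref{weights}. This increases $r_\tau$ by a factor of at most $R^A$, so \eqref{basic} and Lemma \ref{second} still hold. Secondly, by a smooth partition of $\hat{\psi}$ into $O(B^3)$ pieces, we may assume that $\hat{\psi}$ is supported within $B^{-3}$ of a number $\lambda$ with $1/2 \le |\lambda| \le 2$.

Let $D(I) := \E \, |S_I|^{12} w_I^{-5}$. Let $\mathcal{Q}(L)$ be the least number such that $D(I) \le \mathcal{Q}(L) \, \E \, w_I$ for all $d$, all sets $I$ of at most $L$ consecutive integers and all admissible $a_j$. By \eqref{basic}, $S_I \ll \sum_{j \in I} r_j \le (L w_I)^{1/2}$, so $\mathcal{Q}(L) \ll L^6$. We will show that
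\begin{equation} \label{recursion}
\mathcal{Q}(L) \le C B^\epsilon \mathcal{Q}(2L / B) + O(1) \qquad (L \ge B^{24}).
\end{equation}
If $B$ is so large that $C B^\epsilon \le \frac{1}{2} (B/2)^{2 \epsilon}$, then \eqref{recursion} gives $\mathcal{Q}(L) \ll L^{2 \epsilon}$ by induction. The proposition then follows from Lemma \ref{second}.

Sets with fewer than $B^{24}$ elements are covered by the term $O(1)$. By invariance under $u_j$, it is therefore enough to treat $I = \{0, 1, \ldots, L-1\}$ with $L \ge B^{24}$. For $p = (p_1, p_2, p_3) \in \R^3$ with $|p| \le L^{1/8}$, put
\[
b_1 := \frac{p_1}{L}, \qquad b_2 := \frac{p_2}{3 L^2}, \qquad b_3 := \frac{p_3}{2 L^3},
\]
and define $g_p \in \mathrm{SL}_2(\R)$ by
\[
g_p(x,y) := \bigl( e^{-b_2} (x - b_3 y), \; e^{b_2} (y + b_1 (x - b_3 y)) \bigr).
\]
For $|p| > L^{1/8}$, let $g_p$ be the identity. By Lemma \ref{distort},
\begin{equation} \label{move}
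|u_j g_p z - u_j z| \le C |p| + \tfrac{1}{2} |u_j z| \qquad (j \in I).
\end{equation}
Hence, for every non-empty $J \subset I$ and every $p$,
\begin{equation} \label{wratio}
\Bigl( \frac{w_J(g_p \Lambda)}{w_J(\Lambda)} \Bigr)^{\pm 1} \le C \Bigl( 1 + \frac{|p|}{R} \Bigr)^{2A}.
\end{equation}

Now we linearize in $p$. Write $z' = (x', y') = g_p z$, $\zeta = |u_j z|$ and $\Pi = 1 + |p|$. We claim that
\begin{equation} \label{linear}
a_j(x') \psi(q(z')) - a_j(x) \psi \bigl( q(z) + p \cdot \Gamma(x/L) \bigr) \ll L^{-1/2} \Pi^{A + 8} (1 + \zeta)^{-A}.
\end{equation}
Each of the two terms on the left is $O(\Pi^{A+4} (1 + \zeta)^{-A-4})$. For the first, this follows from \eqref{move}. For the second, it holds because $p \cdot \Gamma(x/L) \ll \Pi$ on the support of $a_j$. This gives \eqref{linear} if $|p| > L^{1/8}$ or $\zeta > L^{1/8}$. Otherwise, $|x| \le 2L$ and $y = x^2 + O(L^{1/4})$. Then
\[
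x' = x - b_2 x - b_3 x^2 + O(L^{-5/2}), \qquad y' = y + b_1 x + b_2 x^2 + O(L^{-3/2}).
\]
So $x' = x + O(L^{-7/8})$ and
\[
q(z') = q(z) + b_1 x + 3 b_2 x^2 + 2 b_3 x^3 + O(L^{-3/2}) = q(z) + p \cdot \Gamma(x/L) + O(L^{-3/2}).
\]
Both terms in \eqref{linear} vanish unless $|x - j| \le 2$. In that case, $\psi$ and $\psi'$ are $O(\Pi^A (1 + \zeta)^{-A})$ within distance $O(\Pi)$ of $q(z)$. Since $a_j$ is Lipschitz, \eqref{linear} follows.

For fixed $\Lambda$ and $J \subset I$, define
\[
G_J(p) := \sum_{z \in \Lambda} \sum_{j \in J} a_j(x) \psi \bigl( q(z) + p \cdot \Gamma(x/L) \bigr).
\]
Summing \eqref{linear} and using $\sum_{j \in J} r_j \le (L w_J)^{1/2}$, we have
\begin{equation} \label{SG}
S_J(g_p \Lambda) = G_J(p) + O \bigl( \Pi^{A+8} w_J(\Lambda)^{1/2} \bigr).
\end{equation}
Fix a Schwartz function $\chi$ on $\R^3$ with compact Fourier support and $|\chi| \ge 1$ on the unit ball. Write $\langle G \rangle := R^{-3} \int |G(p) \chi(p/R)|^{12} dp$. The mean defining $D(I)$ is unchanged when $\Lambda$ is replaced by $g_p \Lambda$. We average over $|p| \le R$ and use \eqref{wratio} and \eqref{SG} to get
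\begin{equation} \label{step1}
D(I) \le C \, \E \, \frac{\langle G_I \rangle}{w_I^5} + O(\E \, w_I).
\end{equation}

Split $I$ into the $B$ sets $J = \{ j : i / B \le j / L < (i+1)/B \}$, where $0 \le i < B$. Each has at most $2L/B$ elements. The function
\[
p \mapsto \psi \bigl( q(z) + p \cdot \Gamma(x/L) \bigr) = \int \hat{\psi}(\xi) e(\xi q(z)) e \bigl( p \cdot \xi \Gamma(x/L) \bigr) d\xi
\]
has its frequencies within $C B^{-3}$ of $\lambda \Gamma(x/L)$ when $|x| \le L$. Since $1/L \le B^{-3}$, the Fourier support of $G_J(p) \chi(p/R)$ lies within $C B^{-3}$ of $\lambda \Gamma([i/B, (i+1)/B])$. We rescale $p$ by $\lambda$ and apply Lemma \ref{bdg}, followed by H\"{o}lder's inequality. As $\sum_J w_J = w_I$, this gives
\begin{equation} \label{step2}
\langle G_I \rangle \le C B^\epsilon \Bigl( \sum_J \langle G_J \rangle^{1/6} \Bigr)^6 \le C B^\epsilon w_I^5 \sum_J \frac{\langle G_J \rangle}{w_J^5}.
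\end{equation}
Finally, by \eqref{SG} and \eqref{wratio} again,
\[
\frac{|G_J(p)|^{12}}{w_J(\Lambda)^5} \le C \Bigl( 1 + \frac{|p|}{R} \Bigr)^{10A} \frac{|S_J(g_p \Lambda)|^{12}}{w_J(g_p \Lambda)^5} + O \bigl( \Pi^{12A + 96} w_J(\Lambda) \bigr).
\]
We take the mean over $\Lambda$, use invariance, and integrate against $R^{-3} |\chi(p/R)|^{12}$. The result is
\begin{equation} \label{step3}
\E \, \frac{\langle G_J \rangle}{w_J^5} \le C D(J) + O(\E \, w_J).
\end{equation}
From \eqref{step1}, \eqref{step2} and \eqref{step3}, we get $D(I) \le C B^\epsilon \sum_J D(J) + O(\E \, w_I)$. This is \eqref{recursion}, and Proposition \ref{prop2} is proved.

\section{Proof of Theorem \ref{thm1}}

We may assume $\alpha > 0$. Implied constants may depend on $\alpha$, $\theta$ and $s$, and $N$ is large. We must show that there are $(s + o(1)) N$ pairs $1 \le n < m \le N$ with
\begin{equation} \label{pair}
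|\alpha (m^\theta - n^\theta) - k| \le s / N
\end{equation}
for some integer $k$. This $k$ is unique. Since $m^\theta - n^\theta \ge \theta N^{\theta - 1}$, we have $k \ge 1$ and hence $k \asymp m^\theta - n^\theta$. Put
\[
\lambda_k := (k / \alpha)^{1/\theta}, \qquad G(v) := (1 + v^\theta)^{1/\theta}, \qquad g_k(x) := \lambda_k G(x / \lambda_k).
\]
Then \eqref{pair} says that $|m^\theta - g_k(n)^\theta| \le s / \alpha N$, which implies
\begin{equation} \label{close}
m = g_k(n) + O(m^{1 - \theta} / N).
\end{equation}
We will use
\[
G'(v) = (1 + v^{-\theta})^{1/\theta - 1}, \qquad G''(v) = -(1 - \theta) v^{\theta - 2} (1 + v^\theta)^{1/\theta - 2}.
\]
Fix a small $\omega > 0$, and let $\Omega$ be the triangle $x \ge \omega N$, $y - x \ge \omega N$, $y \le N$.

\bigskip

Firstly, we count the pairs with $(n,m) \in \Omega$, allowing constants to depend on $\omega$. Here $k \asymp N^\theta$ and $\lambda_k \asymp N$. For $x \asymp N$, we have $g_k'(x) - 1 \asymp 1$. So $J_k := \{ x : (x, g_k(x)) \in \Omega \}$ is an interval. By \eqref{close}, replacing the condition $(n,m) \in \Omega$ by $n \in J_k$ changes the count by $O(1)$ for each $k$. Condition \eqref{pair} means that $m - g_k(n)$ lies in an interval with endpoints
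\[
\pm (1 + o(1)) \Delta_k(n), \; \; \text{ where } \; \; \Delta_k(x) := \frac{s \, g_k(x)^{1 - \theta}}{\alpha \theta N} \asymp N^{-\theta}.
\]
Cut each $J_k$ into a large fixed number $B$ of equal parts. On each part, $\Delta_k$ is constant up to a factor $1 + O(1/B)$. We bound the count from above and below by Proposition \ref{prop1}, with $F = G$, $X = Y = N$, $t = \lambda_k / N$, $K \asymp N^\theta$ and $\Delta \asymp N^{-\theta}$. This is allowed for small $\epsilon$, because
\[
\delta_0 \ll N^{-\theta/10 - 2/5} + N^{-13/29} \; \; \text{ and } \; \; \theta < \frac{4}{9} < \frac{13}{29}.
\]
The error is $o(N)$. As $B$ is arbitrary, the count is $\sum_k \int_{J_k} 2 \Delta_k(x) dx + o(N)$. Now
\[
g_{k+1}(x) - g_k(x) = (1 + o(1)) \frac{g_k(x)^{1 - \theta}}{\alpha \theta} = o(N).
\]
Summing over $k$ for fixed $x$, we see that the count equals
\begin{equation} \label{mainterm}
\frac{2s}{N} \, \mathrm{area}(\Omega) + o(N) = s (1 - 2 \omega)^2 N + o(N).
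\end{equation}

\bigskip

Secondly, we bound the number of remaining pairs, with constants independent of $\omega$. Let $X \le V$ be powers of $2$, and consider the pairs with
\[
V \le m < 2V \; \; \text{ and } \; \; X \le \min(n, m - n) < 2X.
\]
We claim that, for some $c = c(\theta) > 0$, their number is
\begin{equation} \label{block}
\ll V X / N + N^{1 - c}.
\end{equation}
In each of two cases, we place the pairs within vertical distance $O(\Delta)$ of a family of curves as in Proposition \ref{prop1}.

Suppose $n \le m/2$. Then $n \asymp X$, $k \asymp V^\theta$ and $\lambda_k \asymp V$. For $v \ll 1$, we have $|G''(v)| \asymp v^{\theta - 2}$ and $G'''(v) \ll v^{\theta - 3}$. Take
\[
Y = V^{1 - \theta} X^\theta, \quad F(v) = \frac{V}{Y} G \Bigl( \frac{X v}{V} \Bigr), \quad t = \frac{\lambda_k}{V}, \quad K \asymp V^\theta, \quad \Delta = \frac{V^{1 - \theta}}{N}.
\]
Then \eqref{F} holds for $v \asymp 1$, and $m = f_t(n) + O(\Delta)$ by \eqref{close}.

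Suppose $n > m/2$. Then $m - n \asymp X$, $k \asymp X V^{\theta - 1}$ and $\lambda_k \asymp \lambda := V (X/V)^{1/\theta}$. For $v \gg 1$, the increasing function $G_1(v) := G(v) - v$ satisfies
\[
G_1 \asymp v^{1 - \theta}, \quad G_1' \asymp v^{-\theta}, \quad |G_1''| \asymp v^{-1 - \theta}, \quad G_1''' \ll v^{-2 - \theta}.
\]
So, at the point $G_1(v)$, its inverse $G_2$ satisfies $G_2' \asymp v^\theta$, $G_2'' \asymp v^{2 \theta - 1}$ and $G_2''' \ll v^{3 \theta - 2}$. We use this for $v \asymp V / \lambda$, where $v^\theta \asymp V / X$. Take
\[
Y = V, \quad F(v) = \frac{\lambda}{V} G_2 \Bigl( \frac{X v}{\lambda} \Bigr), \quad t = \frac{\lambda_k}{\lambda}, \quad K \asymp X V^{\theta - 1}, \quad \Delta = \frac{V^{2 - \theta}}{X N}.
\]
Then \eqref{F} holds on the interval where $F \asymp 1$. By \eqref{close}, we have $m - n = \lambda_k G_1(n / \lambda_k) + O(V^{1 - \theta} / N)$. The error here is $o(X)$, so we may invert and obtain $n = f_t(m - n) + O(\Delta)$.

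In both cases, we may take $K \ge 1$ if there are any pairs at all, and
\[
K \ll N^\theta, \qquad X \le Y \le N, \qquad K X \Delta \asymp V X / N.
\]
If $Y \le X^{3/2}$, we widen the strips by $X^\epsilon \delta_0$ and apply Proposition \ref{prop1}, or count trivially if the width exceeds $1$. The number of pairs is
\begin{align*}
\ll K X (\Delta + X^\epsilon \delta_0) &\ll \frac{VX}{N} + N^\epsilon \bigl( K^{9/10} Y^{2/5} X^{1/5} + K Y^{11/29} X^{5/29} \bigr) \\
&\ll \frac{VX}{N} + N^{9 \theta / 10 + 3/5 + \epsilon} + N^{\theta + 16/29 + \epsilon}.
\end{align*}
This gives \eqref{block} since $\theta < 4/9$. If $Y > X^{3/2}$, we use the trivial bound $KX(1 + \Delta)$. In the first case, $X < V^{1 - 1/(3 - 2\theta)}$, so $KX \ll N^{1 + \theta - 1/(3 - 2 \theta)}$. In the second case, $X < V^{2/3}$, so $KX \ll N^{\theta + 1/3}$. Both exponents are less than $1$ for $\theta < 1/2$, and \eqref{block} is proved.

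Summing \eqref{block} over powers of two $V \le N$ and $X \le \omega N$, we find $O(\omega N) + o(N)$ pairs outside $\Omega$. We add this to \eqref{mainterm}, let $N \to \infty$ and then let $\omega \to 0$. Theorem \ref{thm1} follows.

\section{Proof of Theorem \ref{thm2}}

We may assume that $\epsilon$ is small and, after subdividing the interval, that $H \le x^{2/5}$. Put $X = \sqrt{x}$ and $F(v) = \sqrt{1 - v^2}$. By symmetry, up to an error $O(1)$, the sum is four times the number of $(u,v) \in \Z^2$ with $|u| \le X / \sqrt{2}$ and
\[
0 < v - X F(u/X) \le \sqrt{x + H - u^2} - \sqrt{x - u^2} = (1 + o(1)) \frac{H}{2 \sqrt{x - u^2}}.
\]
We cut the range of $u$ into $B$ equal parts and apply Proposition \ref{prop1} to each, with $K = 1$, $\mathcal{T} = \{1\}$, $Y = X$ and $\Delta \asymp H / X$. This is allowed, as $\delta_0 \ll X^{-2/5}$ and $H / X \ge X^{-2/5 + 2 \epsilon}$. The number of points is
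\[
\Bigl( 1 + O \Bigl( \frac{1}{B} \Bigr) + o(1) \Bigr) \int_{-X/\sqrt{2}}^{X/\sqrt{2}} \frac{H \, du}{2 \sqrt{x - u^2}} = \Bigl( 1 + O \Bigl( \frac{1}{B} \Bigr) + o(1) \Bigr) \frac{\pi H}{4}.
\]
Since $B$ can be arbitrarily large, Theorem \ref{thm2} follows.

\end{document}
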